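\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemmaA}[thmA]{Lemma}
\newtheorem{quA}[thmA]{Question}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
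\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Invariant quasimorphisms and acylindrical hyperbolicity of mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mapping torus of an injective, non-surjective endomorphism of a finitely generated non-abelian free group is acylindrically hyperbolic. The same holds for endomorphisms of non-elementary torsion-free hyperbolic groups. The hyperbolic space is built from a counting quasimorphism that is invariant under the endomorphism.

Together with the known case of automorphisms, this solves a problem of Minasyan and Osin. It also completes the classification of acylindrically hyperbolic one-relator groups: a finitely generated subgroup of a one-relator group is acylindrically hyperbolic unless it is virtually cyclic or a generalized Baumslag--Solitar group.
\end{abstract}

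\section{Introduction}

Let $H$ be a group and let $\phi : H \to H$ be an injective endomorphism. The \emph{mapping torus} (or \emph{ascending HNN extension}) of $\phi$ is the group
$$H*_\phi := \langle H, t \mid t^{-1} h t = \phi(h) \text{ for all } h \in H \rangle.$$
It is \emph{strictly ascending} if $\phi$ is not surjective. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov-hyperbolic space \cite{osin}. This one property has many consequences, among them SQ-universality \cite{DGO}, infinite-dimensional second bounded cohomology with real and with $\ell^p$ coefficients \cite{BF, HO}, and cut points in asymptotic cones \cite{sisto}.

Mapping tori of free groups are coherent \cite{FH} and, in finite rank, residually finite \cite{BS}. They also occupy a special place in the theory of one-relator groups. Minasyan and Osin proved that one-relator groups with at least three generators are acylindrically hyperbolic, by studying actions on Bass--Serre trees \cite{MO}. With two generators the action may fix an end of the tree. The group is then a mapping torus of a free group, and the tree gives no information. They therefore posed the following problem:

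\begin{quA}[{\cite[Problem 8.2]{MO}}]
\label{q}
For which injective endomorphisms $\phi$ of a finitely generated free group $F$ is $F*_\phi$ acylindrically hyperbolic?
\end{quA}

For automorphisms the answer is known. After work of Button and Kropholler \cite{BK} and of Ghosh \cite{ghosh}, Genevois and Horbez proved that in rank at least $2$ the only obstruction is that $\phi$ has finite order in $\Out(F)$ \cite[Corollary 1.5]{GH}. They deduce this from the acylindrical hyperbolicity of $\Aut(F)$, which says nothing about non-surjective endomorphisms. For those, Mutanguha, extending work of Kapovich \cite{kapovich}, showed that $F*_\phi$ is hyperbolic whenever it has no Baumslag--Solitar subgroups \cite{mutanguha}. Relative hyperbolicity has also been studied \cite{krishna}, but it can fail (Remark \ref{rem:relhyp}).

The strongest general result on strictly ascending mapping tori is very recent. Nyberg-Brodda proved that, for non-abelian $F$, the group $F*_\phi$ virtually surjects onto a non-elementary hyperbolic group \cite{NB}. He deduced P.~M.~Neumann's conjecture that non-solvable one-relator groups are SQ-universal, and answered two questions of Grigorchuk on bounded cohomology. Such a quotient does not decide Question \ref{q}, as the group $F \times \Z$ shows. \\

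We answer Question \ref{q} completely, and for a larger class of base groups:

\begin{thmA}[Theorem \ref{thm:main}]
\label{intro:thm:main}
Let $H$ be a non-elementary torsion-free hyperbolic group, for instance a free group of finite rank at least $2$, and let $\phi$ be an injective endomorphism of $H$. If $\phi$ is not surjective, then $H*_\phi$ is acylindrically hyperbolic.

Consequently, $H*_\phi$ is acylindrically hyperbolic if and only if no positive power of $\phi$ is an inner automorphism.
\end{thmA}

Mapping tori of cyclic groups are solvable, so they are never acylindrically hyperbolic. \\

By work of Minasyan--Osin, Button--Kropholler, Minasyan--Valiunas and Nyberg-Brodda (see \cite[Section 2]{NB}), strictly ascending mapping tori were the last undecided case for one-relator groups and their subgroups. Recall that a \emph{generalized Baumslag--Solitar group} is the fundamental group of a finite graph of groups with infinite cyclic vertex and edge groups.

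\begin{corA}[Corollary \ref{cor:onerel}]
\label{intro:cor:onerel}
A finitely generated subgroup of a one-relator group is acylindrically hyperbolic if and only if it is neither virtually cyclic nor a generalized Baumslag--Solitar group.
\end{corA}

Our construction resembles the method by which Fournier-Facio and Wade produce $\Aut$-invariant quasimorphisms \cite{FFW}. They do not make a quasimorphism on $H$ invariant by hand. They carry out the counting construction of Bestvina and Fujiwara \cite{BF} in a larger group, where the automorphisms have become inner, and they choose the elements to be counted inside $H$. For an endomorphism, their observation takes the following form:

\begin{lemmaA}[Lemma \ref{lem:restrict}, after {\cite[Lemma 2.3]{FFW}}]
\label{intro:lem}
Every homogeneous quasimorphism on $H*_\phi$ restricts to a $\phi$-invariant homogeneous quasimorphism on $H$.
\end{lemmaA}

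In \cite{FFW} the counting takes place in a hyperbolic space supplied by \cite{GH}. We have no such space to begin with, so we do the counting first. Suppose that $\phi$ is represented by an injective self-map of a free splitting of $H$ (Definition \ref{def:rep}). Then $H*_\phi$ acts on the direct limit of this map. The limit is a tree, although the action need not be isometric. We pick a segment on the axis of an element of $H$, and count its translates under all of $H*_\phi$. These translates occur at every scale, so for a careless choice the count is infinite. The main step is to find a segment for which it is finite (Propositions \ref{prop:forbidden} and \ref{prop:count}). The signed count is then a $\phi$-invariant quasimorphism, and the unsigned count is, coarsely, the hyperbolic metric that was missing:

\begin{thmA}[Theorem \ref{thm:wpd}]
\label{intro:thm:wpd}
Let $H$ be a finitely generated, torsion-free, non-cyclic group. Let $\phi$ be an injective, non-surjective endomorphism of $H$ that has an injective representative. Then $H*_\phi$ acts on a quasi-tree in such a way that some element of $H$ is loxodromic and WPD.
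\end{thmA}

Quasi-trees were first extracted from quasimorphisms by Manning \cite{manning}. Ours is also close in spirit to the projection complexes of \cite{BBF}, on which \cite{GH} relies. For free groups, the existence of injective representatives is part of Mutanguha's structure theorem \cite{mutanguha}. We follow his strategy to prove the version that we need for free products (Proposition \ref{prop:rep}). \\

With Theorem \ref{intro:thm:main} in hand, the argument of \cite{FFW} applies:

\begin{corA}[Corollary \ref{cor:qm}]
\label{intro:cor:qm}
Let $\phi$ be an injective endomorphism of a non-elementary torsion-free hyperbolic group $H$. Then the space of $\phi$-invariant homogeneous quasimorphisms on $H$ is infinite-dimensional.
\end{corA}

This was known for automorphisms \cite{FFW}, and for free groups \cite[Corollary 3.3]{NB}. The proof in \cite{NB} goes through finite quotients of the mapping torus, whereas ours uses none. \\

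\textbf{Outline:} Section \ref{s:qm} fixes notation and contains Lemma \ref{intro:lem}. Injective representatives are constructed in Section \ref{s:split}, and the counting quasimorphism in Section \ref{s:count}. The main results are proved in Section \ref{s:proof}, and Section \ref{s:outlook} lists two open questions.

\section{Mapping tori and quasimorphisms}
\label{s:qm}

Throughout, $\phi$ is an injective endomorphism of $H$ and $G = H*_\phi$. For $n \in \Z$ we set $H_n := t^n H t^{-n}$, so that
$$\cdots \leq H_{-1} = \phi(H) \leq H_0 = H \leq H_1 \leq \cdots.$$
The union $N$ of this chain is normal in $G$, and $G = N \rtimes \langle t \rangle$. Every element of $N$ is conjugate into $H$.

A function $q : G \to \mathbb{R}$ is a \emph{quasimorphism} if $|q(gh) - q(g) - q(h)|$ is bounded. It is \emph{homogeneous} if moreover $q(g^n) = n q(g)$ for all $g \in G$ and $n \in \Z$. Any quasimorphism $q$ has a \emph{homogenisation} $g \mapsto \lim_n q(g^n)/n$, and homogeneous quasimorphisms are constant on conjugacy classes \cite[Section 2.2]{calegari}.

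\begin{lemma}
\label{lem:restrict}
Let $q$ be a homogeneous quasimorphism on $G$. Then $q(\phi(h)) = q(h)$ for all $h \in H$. Moreover, $q$ vanishes on $H$ if and only if it vanishes on $N$.
\end{lemma}

\begin{proof}
The elements $h$ and $\phi(h)$ are conjugate in $G$, and every element of $N$ is conjugate into $H$.
\end{proof}

Suppose that $G$ acts by isometries on a hyperbolic graph $(X, d)$, and fix $p \in X$. An element $g$ is \emph{loxodromic} if $d(p, g^n p)$ grows linearly. It is \emph{WPD} if for every $r$ there is an $n$ such that only finitely many $h \in G$ satisfy both $d(p, hp) \leq r$ and $d(g^n p, h g^n p) \leq r$. Neither condition depends on $p$. A subgroup is \emph{$s$-normal} if it has infinite intersection with each of its conjugates. We will quote the following results.

\begin{theorem}[{\cite[Theorem 1.2 and Lemma 7.1]{osin}}]
\label{thm:osin}
A group that is not virtually cyclic, and that acts on a hyperbolic graph with a loxodromic WPD element, is acylindrically hyperbolic. In a non-elementary acylindrical action on a hyperbolic space, every $s$-normal subgroup acts non-elementarily.
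\end{theorem}

\begin{theorem}[{\cite[Corollary 4.4]{FFW}}]
\label{thm:FFW}
If $K$ is an $s$-normal subgroup of an acylindrically hyperbolic group, then the restrictions to $K$ of homogeneous quasimorphisms of the ambient group form an infinite-dimensional space.
\end{theorem}

In particular, if $G$ is acylindrically hyperbolic and $H$ is infinite, then $N$, and hence $H$, contains loxodromic WPD elements. So nothing is lost by searching for them in $H$.

\section{Free splittings}
\label{s:split}

In this section and the next, $H$ is finitely generated, torsion-free and not cyclic, and $\phi$ is not surjective. We refer to \cite{serre} for the basic theory of actions on trees.

A \emph{free splitting} of $H$ is a simplicial tree $T$, not a point, with a minimal action of $H$ whose edge stabilizers are trivial. Since $H$ is torsion-free there are no inversions. There are finitely many orbits of edges, a non-trivial element fixes at most one vertex, and $T$ is the union of the axes of the loxodromic elements. The tree $T$ is not a line, as $H$ does not embed in the infinite dihedral group.

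Edges have length $1$. We write $A_y$ for the axis and $\ell(y)$ for the translation length of a loxodromic element $y$. A \emph{half-tree} is a component of the complement of an open edge. A \emph{natural edge} is the closure of a component of the complement of the branch points. The group $H$ acts freely on natural edges. By Grushko's theorem and an Euler characteristic count, there are at most $\beta := 3 \rk(H)$ orbits of them.

\begin{lemma}
\label{lem:trees}
Let $T$ be a free splitting of $H$.
\begin{enumerate}
    \item If $A_y \cap A_z$ is longer than $\ell(y) + \ell(z)$, then $A_y = A_z$.
    \item The stabilizer of an axis is infinite cyclic and acts on it by translations.
    \item Every arc of $T$ lies in an axis.
    \item For every half-tree $Y$ there is $y \in H$ such that $Y \subset yY \subset y^2 Y \subset \cdots$ and $\bigcup_k y^k Y = T$.
\end{enumerate}
\end{lemma}

\begin{proof}
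For Item $1$, replace $z$ by $z^{-1}$ if necessary, so that $y$ and $z$ translate the overlap in the same direction. Then $yz$ and $zy$ agree on its first edge. So $y$ and $z$ commute, and they have the same axis. For Item $2$, the stabilizer is an infinite torsion-free subgroup of the infinite dihedral group. By Item $1$, and because $T$ is not a line, there are two axes with bounded intersection. So the action is irreducible, and Item $3$ is \cite[Lemma 4.3]{paulin}. For Item $4$, take $y$ whose axis crosses the edge that defines $Y$, and which translates away from $Y$.
\end{proof}

\begin{definition}
\label{def:rep}
An \emph{injective representative} of $\phi$ is a free splitting $T$ of $H$, together with an injective continuous map $f : T \to T$ that sends vertices to vertices and satisfies $f(hp) = \phi(h) f(p)$ for all $h \in H$ and $p \in T$.
\end{definition}

Recall that a group is \emph{co-Hopfian} if all of its injective endomorphisms are surjective.

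\begin{proposition}
\label{prop:rep}
Suppose that every non-cyclic, freely indecomposable free factor of $H$ is co-Hopfian. Then $\phi$ has an injective representative.
\end{proposition}

For free groups this is due to Mutanguha \cite[Section 3]{mutanguha}, and the idea of collapsing the short edges in the minimal subtree of $\phi^m(H)$ comes from there. A reader who is interested only in Question \ref{q} may go on to Section \ref{s:count}. \\

Assume the hypothesis of Proposition \ref{prop:rep}. Let $S$ be the Bass--Serre tree of a Grushko decomposition of $H$, whose non-trivial vertex stabilizers are the non-cyclic freely indecomposable free factors. If $A$ is such a stabilizer, then $A$ and $\phi(A)$ fix a vertex in every free splitting. So $\phi$ sends elliptic subgroups of $S$ to elliptic subgroups.

The group $\phi^m(H)$ is not elliptic in $S$ for any $m \geq 1$. Otherwise it lies in a vertex stabilizer $A$, so $\phi^m(A) = A$ by the co-Hopf property. Then $H = A$ by injectivity, and $\phi$ is surjective. Let $S_m \subset S$ be the minimal subtree of $\phi^m(H)$. We regard $S_m$ as a free splitting of $H$, with $H$ acting through $\phi^m$.

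\begin{lemma}
\label{lem:stable}
There are integers $m_0$ and $k$ with the following properties.
\begin{enumerate}
    \item The free splittings $S_m$, for $m \geq m_0$, all have the same non-trivial vertex stabilizers.
    \item If $m \geq 0$ and a vertex $w \in S$ is fixed by a non-trivial element of $\phi^{m+k}(H)$, then $\Stab_H(w) \leq \phi^m(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vertex stabilizer of $S_m$ fixes a vertex of $S_{m+1}$. Letting a vertex stabilizer of $S_{m+1}$ act on $S_m$, we see that it is a free product of vertex stabilizers of $S_m$ and a free group. Consider the sum of $2\rk(U) - 1$ over the conjugacy classes of non-trivial vertex stabilizers $U$ of $S_m$. By Grushko's theorem this sum is at most $2\rk(H)$, and it strictly increases from $m$ to $m+1$ unless the non-trivial stabilizers stay the same. This proves Item $1$.

Let $\cU$ be the set of non-trivial vertex stabilizers of $S_{m_0}$. For $U \in \cU$, the group $\phi(U)$ lies in a unique member of $\cU$. This defines a self-map of the finite set of conjugacy classes in $\cU$. Let $k$ be the size of this set, and call $U$ \emph{periodic} if its class is periodic.

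Let $U$ be periodic and let $m \geq 0$. Choose a positive multiple $s \geq \max\{m, m_0\}$ of the period, and compose $\phi^s$ with an inner automorphism to obtain $\psi$ with $\psi(U) \leq U$. As $s \geq m_0$, the group $\psi(U)$ lies in a vertex stabilizer $A$ of $S$. Now $A$ fixes a vertex of $S_{m_0}$ and meets $U$ non-trivially, so $A \leq U$. Hence $\psi(A) \leq \psi(U) \leq A$, and the co-Hopf property gives $U = A = \psi(U)$. Thus periodic members of $\cU$ are vertex stabilizers of $S$, and $\phi^s(U) \in \cU$. If $U' \in \cU$ contains $\phi^m(U)$, then $U'$ is periodic and $\phi^{s-m}(U') \leq \phi^s(U)$, so $U' = \phi^m(U)$. Therefore $\phi^m(U)$ is a vertex stabilizer of $S$.

Finally, suppose that $\phi^{m+k}(y) \neq 1$ fixes $w \in S$. All further iterates of $y$ are elliptic in $S$, so $y$ lies in a member of $\cU$. Then $\phi^k(y)$ lies in a periodic member $U$. The vertex stabilizer $\phi^m(U)$ meets $\Stab_H(w)$ non-trivially, so the two are equal.
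\end{proof}

\begin{lemma}
\label{lem:chain}
Let $B_1 \geq B_2 \geq \cdots$ be subgroups of $H$ such that each $B_i$ contains some $\phi^m(H)$, and each $\phi^m(H)$ contains some $B_i$. Let $Y_i \subset S$ be the minimal subtree of $B_i$. Then the number of edges of $Y_i / B_i$ is unbounded.
\end{lemma}

\begin{proof}
Suppose that it is bounded. The inclusions $Y_{i+1} \subset Y_i$ induce maps between the finite graphs $\Gamma_i := Y_i/B_i$. For fixed $i$, the images of $\Gamma_j$ in $\Gamma_i$ decrease with $j$, so they stabilize to a connected subgraph. Replace $\Gamma_i$ by this subgraph, $Y_i$ by the component of its preimage that contains $Y_j$ for large $j$, and $B_i$ by the stabilizer in $B_i$ of this component. The new trees and groups are still nested, the hypothesis on the groups still holds, and now $\Gamma_{i+1} \to \Gamma_i$ is surjective. The sizes of the graphs are bounded, so after discarding finitely many terms these maps are isomorphisms. We identify all the $\Gamma_i$ with one graph $\Gamma$. Discarding more terms, we may assume that each vertex of $\Gamma$ has trivial vertex group for all $i$, or non-trivial vertex group for all $i$.

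Let $\omega \in \Gamma$ be a vertex of the second kind, and fix $i$. Choose $m$ with $\phi^m(H) \leq B_i$, then $j \geq i$ with $B_j \leq \phi^{m+k}(H)$, and then a lift $w \in Y_j$ of $\omega$. Lemma \ref{lem:stable} gives $\Stab_H(w) \leq B_i$. The same then holds for every lift of $\omega$ to $Y_i$. It follows that every vertex of $Y_{i+1}$, of either kind, has the same stabilizer in $B_i$ as in $B_{i+1}$.

Now let $e$ be an oriented edge of $Y_i$ that starts at a vertex $w \in Y_{i+1}$. Some oriented edge of $Y_{i+1}$ starting at $w$ has the same image in $\Gamma$. The two edges differ by an element of $\Stab_{B_i}(w) \leq B_{i+1}$, so $e \subset Y_{i+1}$. By connectedness, $Y_i = Y_{i+1}$. The groups $B_i$ and $B_{i+1}$ act freely on the edges of this tree with the same orbits, so they are equal. Thus the chain $(B_i)$ is constant. Then the chain $(\phi^m(H))$ is eventually constant, and $\phi$ is surjective, a contradiction.
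\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
The splittings $S_{m_0}$ and $S_{m_0+1}$ have the same elliptic subgroups, so there are equivariant maps between them in both directions. By cocompactness, these are quasi-isometries. Let $\theta : S_{m_0} \to S_{m_0+1}$ be one of them. It sends the axis of each loxodromic $y \in \phi^{m_0}(H)$ to within uniformly bounded Hausdorff distance of the axis of $\phi(y)$. Minimal subtrees are unions of axes. So restricting $\theta$ to $S_m$ and projecting to $S_{m+1}$ gives an equivariant quasi-isometry $S_m \to S_{m+1}$ for each $m \geq m_0$, with constants independent of $m$. We use it to identify the ends of $S_m$ with those of $S_{m+1}$.

\begin{claim}
There is $\kappa \geq 1$, independent of $m \geq m_0$, with the following property. If one of the trees $S_m, S_{m+1}$ has a natural edge of length $L > \kappa^2$, then the other has a natural edge of length at least $L/\kappa - \kappa$ that induces the same partition of the ends.
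\end{claim}

\begin{proof}[Proof of Claim]
Choose $\kappa$ so that lines at distance $L$ in either tree correspond to lines at distance at least $L/\kappa - \kappa$ in the other. The \emph{hull} of a set of at least two ends is the union of the lines joining them. A partition of the ends into two such sets is induced by a natural edge of length $L > 0$ if and only if the two hulls are at distance $L$. Indeed, every direction at every point contains an end, so the bridge between two disjoint hulls has branch points at its extremities and nowhere else. The claim follows.
\end{proof}

Each $S_m$ has at most $\beta$ orbits of natural edges. So there are an infinite set $I \subset \mathbb{N}$ and a constant $M$ such that, as $m \to \infty$ in $I$, those lengths of natural edges of $S_m$ and $S_{m+1}$ that exceed $M$ tend to infinity. Call a natural edge \emph{short} if its length is at most $M$, and \emph{long} otherwise. Let $m \in I$ be large. Let $Y$ and $Y'$ be the trees obtained from $S_m$ and $S_{m+1}$ by collapsing the short edges, each long edge being regarded as a single edge. By the claim, the edges of $Y$ and of $Y'$ induce the same partitions of the ends. A tree is determined by its half-trees and their nesting, so $Y$ and $Y'$ are equivariantly isomorphic.

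The inclusion $S_{m+1} \subset S_m$ intertwines the action of $h$ with that of $\phi(h)$. It sends branch points to branch points, and so it sends short edges to concatenations of short edges. It therefore descends to a map $f : Y \cong Y' \to Y$ with $f(hp) = \phi(h)f(p)$. This map sends vertices to vertices, and reduced edge paths to reduced, possibly trivial, edge paths. Let $T$ be obtained from $Y$ by collapsing every edge that is sent to a point by some power of $f$. The induced map $T \to T$ has the same properties, and it sends no edge to a point. Once made linear on edges, it is injective.

It remains to show that $T$ is not a point for some large $m \in I$. The sets of edges collapsed by $f^j$ are $H$-invariant and increase with $j$, and they stabilize as soon as two consecutive ones agree. So if $T$ is a point, then $f^\beta(Y)$ is a single vertex, which is fixed by $\phi^\beta(H)$. Let $Z \subset S_m$ be the preimage of this vertex, and let $B$ be the stabilizer of $Z$ in $\phi^m(H)$. Then
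$$\phi^{m+\beta}(H) \leq B \leq \phi^m(H),$$
and $Z/B$ has at most $\beta M$ edges. If this happened for infinitely many $m$, then values of $m$ spaced at least $\beta$ apart would contradict Lemma \ref{lem:chain}.
\end{proof}

\section{The counting machinery}
\label{s:count}

For this section we fix an injective representative $f : T \to T$ of the non-surjective endomorphism $\phi$. No co-Hopf assumption is needed.

Note that $f$ is not surjective. Otherwise it permutes the natural edges, and it sends their $H$-orbits bijectively to their $\phi(H)$-orbits. Since $H$ acts freely on natural edges with finitely many orbits, this forces $\phi(H) = H$.

\subsection{The limit tree}

Let $\cT$ be the direct limit of $f$, that is, the quotient of $T \times \mathbb{N}$ by the relation $(p, n) \sim (f(p), n+1)$. The formulas
$$h \cdot (p, n) = (\phi^n(h) p, n), \qquad t \cdot (p, n) = (p, n+1)$$
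define an action of $G$ on $\cT$. Identify $T$ with $T \times \{0\}$, and set $T_n := t^n T$ for $n \in \Z$. Then $\cT$ is the union of the chain
$$\cdots \subsetneq T_{-1} = f(T) \subsetneq T_0 = T \subsetneq T_1 \subsetneq \cdots.$$
Transporting the simplicial structure by $t^n$ makes $T_n$ a free splitting of $H_n$. Each edge of $T_n$ is a non-trivial edge path in $T_{n+1}$. Let $V$ be the union of the vertex sets of the $T_n$, which is $G$-invariant. Two points $v, w \in V$ are joined by an arc $[v, w]$, which is the same in all large $T_n$. Three points of $V$ span a tripod with center in $V$, and $G$ sends arcs to arcs. From now on, all arcs have their endpoints in $V$.

If an arc $J$ is an edge path in $T_n$, we denote its number of edges by $|J|_n$. Thus
\begin{equation}
\label{eq:lengths}
|J|_n \leq |J|_{n+1}, \qquad |tJ|_{n+1} = |J|_n, \qquad |xJ|_n = |J|_n \quad \text{for } x \in H_n.
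\end{equation}
A loxodromic element $y \in H_n$ has the same axis $A_y$ in all the later trees, and we write $\ell_n(y)$ for its translation length in $T_n$. For $n \geq 0$ let
$$\lambda_n := \max \{ |e|_n : e \text{ is an edge of } T_0 \}.$$
This is finite, and $|J|_n \leq |J|_0 \lambda_n$ for every edge path $J$ in $T_0$. In particular,
\begin{equation}
\label{eq:block}
|b|_n \leq \lambda_1 \lambda_n \quad \text{for every edge } b \text{ of } T_{-1}.
\end{equation}

By Lemma \ref{lem:trees}, every half-tree of $T$ contains a translate of every edge. So some arc, and hence the axis of some $a \in H$, crosses every orbit of edges. Then $\ell_n(a) \geq \lambda_n$ for all $n \geq 0$. Since $T$ is not a line, there is an edge path $\rho$ in $T$ that runs along three fundamental domains of $A_a$ and later leaves $A_a$. We fix such an arc $\rho$. Its purpose is to prevent elements from acquiring too many roots in $N$.

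\begin{lemma}
\label{lem:roots}
Let $y \in H$ be loxodromic with $\rho \subset A_y$. For every $n \geq 0$, the group $\Stab_{H_n}(A_y)$ is generated by an element $z$ with $\ell_n(z) \geq \lambda_n$. Consequently, $\langle y \rangle$ has finite index in $\Stab_N(A_y)$.
\end{lemma}

\begin{proof}
The stabilizer is generated by a loxodromic element $z$, by Lemma \ref{lem:trees}. In $T_n$, the intersection $A_z \cap A_a$ has length at least $3 \ell_n(a)$, and $A_z \neq A_a$. The same lemma then gives $\ell_n(z) \geq 2\ell_n(a) \geq \lambda_n$. So the index of $\langle y \rangle$ in $\langle z \rangle$ is $\ell_n(y)/\ell_n(z) \leq \ell_0(y)$, and this bound does not depend on $n$.
\end{proof}

\subsection{A forbidden arc}

A \emph{sheet} is a subset of $\cT$ of the form $x T_{-1}$, where $x \in N$. We want an arc of $T_0$ that lies in no sheet. The difficulty is that $x$ ranges over all of $N$, so an edge of $T_0$ may lie in infinitely many sheets. The next lemma shows that this does not happen for a suitable longer arc.

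We use a classical fact about words. If a word is not a proper power, then its lexicographically least cyclic permutation is \emph{unbordered}: no proper non-empty prefix is also a suffix \cite[Section 5.1]{lothaire}.

\begin{lemma}
\label{lem:finite}
There is an edge path $\tau \supset \rho$ in $T_0$ that lies in only finitely many sheets.
\end{lemma}

\begin{proof}
Choose a loxodromic $u \in H$ with $\rho \subset A_u$. Let $\tau \subset A_u$ be an edge path that contains $\rho$ and $2\lambda_1 + 1$ consecutive fundamental domains for $u$. Let $b_1, \ldots, b_R$ represent the $H_{-1}$-orbits of oriented edges of $T_{-1}$. We fix $n \geq 0$ and show that $\tau$ lies in at most $R \lambda_1$ sheets $xT_{-1}$ with $x \in H_n$. This bound is independent of $n$, so it proves the lemma.

Let $z$ generate $\Stab_{H_n}(A_u)$, and set $\ell := \ell_n(z)$. Then $\ell \geq \lambda_n$ by Lemma \ref{lem:roots}. Write $A_u$ as a bi-infinite path $(e_i)_{i \in \Z}$ of oriented edges of $T_n$, and let the letter $w_i$ be the $H_n$-orbit of the pair $(e_i, e_{i+1})$. The sequence $(w_i)$ has period $\ell$, and we claim that this is its least period. If $\delta$ is a period, choose $x_i \in H_n$ sending $(e_i, e_{i+1})$ to $(e_{i+\delta}, e_{i+\delta+1})$. Then $x_i$ and $x_{i+1}$ agree on $e_{i+1}$, so they are equal. Hence a single element of $H_n$ translates $A_u$ by $\delta$, and $\ell$ divides $\delta$.

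We may therefore shift the indices so that $w_1 \cdots w_\ell$ is unbordered. Since $\ell \leq \ell_n(u)$, we may also assume that $e := e_1$ lies in the middle one of the $2\lambda_1 + 1$ fundamental domains. Then $\tau$ extends for at least $\lambda_1 \lambda_n$ edges of $T_n$ on either side of $e$.

Suppose that $\tau \subset x T_{-1}$ with $x \in H_n$, and let $b$ be the edge of $T_{-1}$ such that $e \subset xb$. The tree $xT_{-1}$ does not branch in the interior of $xb$, so \eqref{eq:block} implies that $xb \subset \tau$. Orient $b$ so that $xb$ points in the direction of $A_u$. Multiplying $x$ on the right by an element of $H_{-1}$ does not change the sheet, so we may assume that $b = b_j$ for some $j$. Then $x^{-1}e$ is one of the edges of $T_n$ that make up $b_j$. This edge determines $x$, because edge stabilizers are trivial.

Suppose that $x$ and $x'$ give the same $j$, and that $x'^{-1}e$ comes $\delta$ steps after $x^{-1}e$ in $b_j$, where $0 < \delta < \ell$. Let $\alpha \subset b_j$ be the path with first edge $x^{-1}e$ and last edge $x'^{-1}e$. Both $x\alpha$ and $x'\alpha$ lie in $A_u$, namely
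$$x \alpha = e_1 \cdots e_{\delta+1}, \qquad x' \alpha = e_{1-\delta} \cdots e_1.$$
These paths are in the same $H_n$-orbit. So $w_1 \cdots w_\delta = w_{1-\delta} \cdots w_0 = w_{\ell - \delta + 1} \cdots w_\ell$, which is impossible for an unbordered word. Hence, for each $j$, the edges $x^{-1}e$ are at least $\ell$ steps apart. As $|b_j|_n \leq \lambda_1 \lambda_n \leq \lambda_1 \ell$, there are at most $\lambda_1$ of them.
\end{proof}

\begin{lemma}
\label{lem:half}
No sheet contains a half-tree of $T_0$.
\end{lemma}

\begin{proof}
Suppose that $x T_{-1}$ contains a half-tree $Y$ of $T_0$, where $x \in H_n$ and $n \geq 0$. The edges of $T_n$ that lie in $T_{-1}$ fall into finitely many $H_{-1}$-orbits, and $H_n$ acts freely on edges. So each edge of $T_n$ lies in only finitely many $H_n$-translates of $T_{-1}$.

Take $y \in H$ as in Item $4$ of Lemma \ref{lem:trees}. The sheets $y^k x T_{-1}$, for $k \geq 0$, all contain $Y$, so there are finitely many of them. One of them, say $x' T_{-1}$, contains $y^k Y$ for infinitely many $k$, and therefore contains $T_0$. But then
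$$T_{-1} \subsetneq x' T_{-1} \subsetneq x'^2 T_{-1} \subsetneq \cdots$$
is an infinite family of $H_n$-translates of $T_{-1}$ with an edge in common, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:forbidden}
There are a loxodromic element $g \in H$ and a vertex $p$ of $T_0$ on $A_g$ such that $[p, gp]$ contains $\rho$ and lies in no sheet.
\end{proposition}

\begin{proof}
Let $Z_1, \ldots, Z_k$ be the sheets that contain the arc $\tau_0 := \tau$ of Lemma \ref{lem:finite}. Given $\tau_{i-1}$, the half-tree of $T_0$ beyond its last edge has a vertex outside $Z_i$, by Lemma \ref{lem:half}. Let $\tau_i$ be the prolongation of $\tau_{i-1}$ to this vertex. Then $\tau_k$ contains $\tau$ and lies in none of the $Z_i$, so it lies in no sheet. By Lemma \ref{lem:trees}, it lies on the axis of an element of $H$. A large power $g$ of this element has a fundamental domain $[p, gp]$ containing $\tau_k$.
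\end{proof}

\subsection{The counting quasimorphism}

Fix $g$ and $p$ as in Proposition \ref{prop:forbidden}, and set
$$\sigma := [p, g^3 p], \qquad E := \Stab_N(A_g).$$
By Lemmas \ref{lem:trees} and \ref{lem:roots}, the group $E$ preserves the orientation of $A_g$ and contains $\langle g \rangle$ with finite index. The first part of the next lemma says that $T_0$ contains no shrunken copies of $\sigma$.

\begin{lemma}
\label{lem:copies}
Let $h \in G$.
\begin{enumerate}
    \item If $h\sigma \subset T_0$, then $|h\sigma|_n \geq |\sigma|_n \geq \lambda_n$ for all large $n$.
    \item If $h \sigma \subset A_g$, then $h \in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h = x t^k$ with $x \in N$ and $k \in \Z$, and suppose that $h \sigma \subset T_0$. Then
$$\sigma \subset t^{-k} x^{-1} T_0 = (t^{-k} x^{-1} t^k) \, T_{-k}.$$
If $k \geq 1$, the right-hand side lies in a sheet, which contradicts Proposition \ref{prop:forbidden}. So $k \leq 0$. For $n \geq 0$ such that $x \in H_n$, the relations \eqref{eq:lengths} give $|h\sigma|_n = |\sigma|_{n-k} \geq |\sigma|_n$. Moreover, $|\sigma|_n \geq |\rho|_n \geq \lambda_n$. This proves Item $1$.

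Now suppose that $h\sigma \subset A_g$. Since $|h \sigma|_n \geq 3\ell_n(g)$, the arc $h\sigma$ contains $g^j [p, gp]$ for some $j$. If $k \leq -1$, then $h\sigma \subset x T_{-1}$, so $[p, gp]$ lies in the sheet $g^{-j} x T_{-1}$. Hence $k = 0$ and $h \in H_n$. The elements $g$ and $hgh^{-1}$ have the same translation length in $T_n$, and their axes share the arc $h \sigma$, of length $3\ell_n(g)$. So $hA_g = A_g$ by Lemma \ref{lem:trees}.
\end{proof}

We count non-overlapping copies of $\sigma$, as in \cite{brooks, EF, BF}.

\begin{definition}
For $v, w \in V$, let $c(v, w)$ be the supremum of the sizes of families of $G$-translates of $\sigma$ that lie in $[v, w]$ and have pairwise disjoint interiors. Define $c^+(v, w)$ in the same way, allowing only translates that are oriented from $v$ to $w$.
\end{definition}

\begin{proposition}
\label{prop:count}
The functions $c$ and $c^+$ are $G$-invariant and take finite values. If $r \in V \cap [v, w]$, then
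\begin{equation}
\label{eq:additive}
c(v, r) + c(r, w) \leq c(v, w) \leq c(v, r) + c(r, w) + 1,
\end{equation}
and the same holds for $c^+$.
\end{proposition}

\begin{proof}
Invariance holds by definition. For finiteness we may apply a power of $t$, and so assume that $v$ and $w$ are vertices of $T_0$. Suppose that $[v, w]$ contains $k$ translates of $\sigma$ with disjoint interiors. For large $n$, Lemma \ref{lem:copies} gives
$$k \lambda_n \leq |[v, w]|_n \leq |[v, w]|_0 \, \lambda_n.$$
So $c^+(v, w) \leq c(v, w) \leq |[v, w]|_0$. Finally, \eqref{eq:additive} holds because at most one member of a family has $r$ in its interior.
\end{proof}

\begin{corollary}
\label{cor:explicit}
The function $h \mapsto c^+(p, hp) - c^+(hp, p)$ is a quasimorphism on $G$. Its homogenisation restricts to a $\phi$-invariant quasimorphism on $H$, with value $1/3$ at $g$.
\end{corollary}

\begin{proof}
Let $\Delta(v, w) := c^+(v, w) - c^+(w, v)$. If $r \in V \cap [v, w]$, then $\Delta(v, w)$ differs from $\Delta(v, r) + \Delta(r, w)$ by at most $1$. Applying this to the center of the tripod spanned by $p$, $hp$ and $hh'p$, and using invariance, we get $|\Delta(p, hh'p) - \Delta(p, hp) - \Delta(p, h'p)| \leq 3$. By Lemma \ref{lem:copies}, the only translates of $\sigma$ in $A_g$ are the $E$-translates, so $\Delta(p, g^{3k}p) = k$. Invariance under $\phi$ is Lemma \ref{lem:restrict}.
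\end{proof}

\begin{example}
\label{ex:squares}
Let $H$ be free on $x$ and $y$, let $\phi(x) = x^2$ and $\phi(y) = y^2$, and let $T$ be the Cayley tree. An edge labelled $x$ contains $2^n$ non-overlapping $G$-translates of itself, for every $n$. So Proposition \ref{prop:count} would fail if $\sigma$ were an edge.
\end{example}

\section{Proofs of the main results}
\label{s:proof}

\subsection{From the count to a quasi-tree}

We begin with Theorem \ref{intro:thm:wpd}. By a \emph{quasi-tree} we mean a connected graph that is quasi-isometric to a tree.

\begin{theorem}
\label{thm:wpd}
Let $H$ be a finitely generated, torsion-free, non-cyclic group. Let $\phi$ be an injective, non-surjective endomorphism of $H$ that has an injective representative. Then $H*_\phi$ acts on a quasi-tree in such a way that some element of $H$ is loxodromic and WPD.
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{s:count}. Let $X$ be the graph with vertex set $V$, in which distinct vertices $v$ and $w$ are adjacent if $c(v, w) \leq 1$. The group $G$ acts on $X$ by automorphisms. Let $d$ be the path metric. We claim that for distinct $v, w \in V$,
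\begin{equation}
\label{eq:metric}
\frac{c(v, w) + 1}{2} \leq d(v, w) \leq \max \{ c(v, w), 1 \}.
\end{equation}
Applying \eqref{eq:additive} at the center of a tripod shows that $c + 1$ satisfies the triangle inequality. It is at most $2$ on adjacent vertices, which gives the lower bound. For the upper bound, suppose that $k := c(v, w) \geq 2$. Cut $[v, w]$ into $k$ arcs, each containing one member of a maximal family. By \eqref{eq:additive}, each of these arcs has $c = 1$. So $v$ and $w$ are joined by a path of length $k$ in $X$, all of whose vertices lie on $[v, w]$.

\medskip

\emph{The graph $X$ is a quasi-tree.} If $v = v_0, \ldots, v_s = w$ is any path in $X$, then the arcs $[v_i, v_{i+1}]$ cover $[v, w]$. So each $r \in V \cap [v, w]$ satisfies $c(v_i, r) \leq 1$ for some $i$, and is at distance at most $1$ from the path.

Let $\gamma$ be a geodesic of $X$ from $v$ to $w$, and let $v = r_0, \ldots, r_k = w$ be a path in $X$ with vertices on $[v, w]$. Each $r_i$ is within distance $1$ of a vertex $r_i'$ of $\gamma$, where we take $r_0' = v$ and $r_k' = w$. Since $d(r_i', r_{i+1}') \leq 3$, every point of $\gamma$ is within distance $3/2$ of some $r_i'$. It is therefore within distance $7/2$ of every path from $v$ to $w$. In particular, geodesic triangles are uniformly slim, and $X$ is a quasi-tree by Manning's bottleneck criterion \cite[Theorem 4.6]{manning}.

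\medskip

\emph{The element $g$ is loxodromic and WPD.} Set $p_i := g^{3i}p$, so that $[p_i, p_{i+1}] = g^{3i}\sigma$ and $c(p_i, p_j) \geq |i - j|$. By \eqref{eq:metric}, the element $g$ is loxodromic on $X$.

Let $r \geq 1$ be an integer, and put $M := 2r$ and $n := 2M + 1$. Suppose that $h \in G$ satisfies $d(p_0, hp_0) \leq r$ and $d(p_n, hp_n) \leq r$. Then $c(p_0, hp_0) < M$ and $c(p_n, hp_n) < M$ by \eqref{eq:metric}. In $\cT$ we have
$$[hp_0, hp_n] \subset [hp_0, p_0] \cup [p_0, p_n] \cup [p_n, hp_n].$$
The first arc on the right meets $[hp_0, hp_n]$ in an initial segment. This segment does not reach $hp_M$, because $c(hp_0, hp_M) \geq M$. In the same way, the third arc meets $[hp_0, hp_n]$ in a terminal segment that does not reach $hp_{M+1}$. Therefore
$$h g^{3M} \sigma = [hp_M, hp_{M+1}] \subset [p_0, p_n] \subset A_g,$$
and $h \in E$ by Lemma \ref{lem:copies}. The group $E$ is a finite union of cosets of $\langle g \rangle$, and $g$ is loxodromic. So only finitely many $h \in E$ satisfy $d(p_0, hp_0) \leq r$.
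\end{proof}

\subsection{The proof of Theorem \ref{intro:thm:main}}

Proposition \ref{prop:rep}, Theorem \ref{thm:wpd} and Theorem \ref{thm:osin} combine to give:

\begin{corollary}
\label{cor:cohopf}
Let $H$ be a finitely generated, torsion-free, non-cyclic group whose non-cyclic, freely indecomposable free factors are co-Hopfian. Then every strictly ascending mapping torus of $H$ is acylindrically hyperbolic. \qed
\end{corollary}

\begin{theorem}
\label{thm:main}
Let $H$ be a non-elementary torsion-free hyperbolic group, and let $\phi$ be an injective endomorphism of $H$. If $\phi$ is not surjective, then $H*_\phi$ is acylindrically hyperbolic.

Consequently, $H*_\phi$ is acylindrically hyperbolic if and only if no positive power of $\phi$ is an inner automorphism.
\end{theorem}

\begin{proof}
A non-cyclic, freely indecomposable free factor of $H$ is a one-ended torsion-free hyperbolic group, and Sela proved that such groups are co-Hopfian \cite{sela}. (If $H$ is free, there are no such factors.) So the first statement follows from Corollary \ref{cor:cohopf}.

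No power of a non-surjective endomorphism is inner, so for the second statement we may assume that $\phi$ is an automorphism. In that case, Genevois and Horbez proved that $H \rtimes_\phi \Z$ is acylindrically hyperbolic exactly when $\phi$ has infinite order in $\Out(H)$ \cite[Corollary 1.5]{GH}.
\end{proof}

\begin{remark}
\label{rem:relhyp}
The conclusion cannot be strengthened to relative hyperbolicity. In Example \ref{ex:squares}, the subgroups $\langle x, t \rangle$ and $\langle y, t \rangle$ are copies of $\mathrm{BS}(1, 2)$, so they are parabolic in any relatively hyperbolic structure on $G$. Their intersection is infinite, so they lie in the same maximal parabolic subgroup. But together they generate $G$.
\end{remark}

\subsection{One-relator groups}

We use the following reduction, which extends to subgroups a result of Minasyan and Valiunas, and builds on \cite{MO, BK}.

\begin{theorem}[{\cite[Proposition 2.2]{NB}}]
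\label{thm:NB}
A finitely generated subgroup of a one-relator group is acylindrically hyperbolic, or virtually cyclic, or a generalized Baumslag--Solitar group, or a strictly ascending mapping torus of a finitely generated non-abelian free group.
\end{theorem}

\begin{corollary}
\label{cor:onerel}
A finitely generated subgroup of a one-relator group is acylindrically hyperbolic if and only if it is neither virtually cyclic nor a generalized Baumslag--Solitar group.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, the last case of Theorem \ref{thm:NB} is contained in the first. Conversely, virtually cyclic groups have no non-elementary actions. In a generalized Baumslag--Solitar group the vertex groups are infinite cyclic and $s$-normal, so Theorem \ref{thm:osin} rules out acylindrical hyperbolicity.
\end{proof}

\begin{remark}
Acylindrically hyperbolic groups are SQ-universal and have infinite-dimensional second bounded cohomology \cite{DGO, BF}. So Theorem \ref{thm:main} gives a second proof of the main case of \cite[Theorems B and C]{NB}. It does not recover the virtual surjection of \cite[Theorem A]{NB}.
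\end{remark}

\subsection{Invariant quasimorphisms}

\begin{corollary}
\label{cor:qm}
Let $\phi$ be an injective endomorphism of a non-elementary torsion-free hyperbolic group $H$. Then the space of $\phi$-invariant homogeneous quasimorphisms on $H$ is infinite-dimensional.
\end{corollary}

\begin{proof}
The space of $\Aut(H)$-invariant homogeneous quasimorphisms is infinite-dimensional \cite{FFW}, so we may assume that $\phi$ is not surjective. Then $G$ is acylindrically hyperbolic by Theorem \ref{thm:main}. The subgroup $N$ is infinite and normal, so by Theorem \ref{thm:FFW} the homogeneous quasimorphisms of $G$ restrict to an infinite-dimensional space on $N$. By Lemma \ref{lem:restrict}, restricting further to $H$ is injective on this space, and yields $\phi$-invariant quasimorphisms.
\end{proof}

\section{Outlook}
\label{s:outlook}

We end with two questions that our method leaves open.

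\subsection{Other base groups}

For automorphisms, the criterion of Genevois and Horbez applies to every finitely generated group with infinitely many ends \cite{GH}. For endomorphisms, some hypothesis on the free factors, like that of Corollary \ref{cor:cohopf}, is needed.

\begin{example}
Let $A$ be a finitely presented torsion-free group that contains every finitely presented torsion-free group \cite{chiodo}, and let $H = A * \Z$. An embedding $H \times \Z \to A$ restricts to an injective, non-surjective endomorphism $\phi$ of $H$. Every non-trivial element of $N$ is conjugate into $\phi(H)$, so its centralizer contains $\Z^2$. Loxodromic elements of acylindrical actions have virtually cyclic centralizers, so $N$ contains none. By Theorem \ref{thm:osin}, the group $H*_\phi$ is not acylindrically hyperbolic.
\end{example}

On the other hand, we see no reason why torsion should matter. Allowing it leads to splittings with finite edge stabilizers, where an edge path is no longer determined by the word that records its turns. So Lemma \ref{lem:finite} would need a different proof.

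\begin{question}
Does Theorem \ref{thm:main} hold for non-elementary hyperbolic groups with torsion?
\end{question}

\subsection{Generalized loxodromic elements}

An element of a group is \emph{generalized loxodromic} if it is loxodromic and WPD for some action on a hyperbolic space. Our proof shows this for every $g \in H$ whose axis contains one fixed arc of $T$, namely the arc $\tau_k$ from the proof of Proposition \ref{prop:forbidden}. In the other direction, no element of a Baumslag--Solitar subgroup is generalized loxodromic.

\begin{question}
Let $\phi$ be an injective endomorphism of a finitely generated free group $F$. Suppose that $g \in F$ is non-trivial, and that no positive power of $g$ lies in a Baumslag--Solitar subgroup of $F*_\phi$. Is $g$ a generalized loxodromic element of $F*_\phi$?
\end{question}

\end{document}
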